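\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.5in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pj}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\ep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{Blow-ups of Closed Manifolds and Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed smooth manifold, after finitely many real blow-ups along smooth submanifolds, carries a smooth Riemannian metric of nonpositive sectional curvature. The metric is locally a product of surfaces and a Euclidean space, and totally geodesic hypersurfaces cut the blow-up into products of associahedra of dimensions one and two. For the real locus of a smooth projective variety, the blow-ups can be taken to be algebraic. Above dimension two, nonpositive curvature cannot be improved to negative curvature.
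\end{abstract}

\maketitle
\baselineskip=15pt

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Real blow-ups can turn a sphere into an aspherical manifold. The basic example is the double cover of the real moduli space $\overline{\mathcal M}_{0,n}(\R)$, which Kapranov obtained from the Coxeter complex of type $A$ \cite{kap}. Carr and Devadoss showed that the minimal blow-up of any simplicial Coxeter complex is tiled by graph-associahedra \cite{cd}. Davis, Januszkiewicz and Scott explained the asphericity of such spaces by means of piecewise Euclidean metrics of nonpositive curvature \cite{djs}. This paper shows that \emph{every} closed smooth manifold has a blow-up which is tiled by products of associahedra and is nonpositively curved in the \emph{Riemannian} sense.

The closest earlier results are of two kinds. Gromov's M\"obius band hyperbolization \cite[Section 3.4]{gro2} and the constructions of \cite{djs} blow up the strata of a cellulated manifold, but their metrics are singular. This is a real distinction, since there are closed smooth manifolds with a singular metric of nonpositive curvature and no Riemannian one \cite{djl}. Ontaneda's Riemannian hyperbolization \cite{ont} gives smooth metrics, even of negative curvature, but it replaces every top-dimensional cell by a large hyperbolic manifold and is not a blow-up. In dimension three one has hyperbolic knots \cite{mye} and Leeb's gluing theorem \cite{lee}, neither of which is used here. It is essential that we allow no blow-downs: with them, Mikhalkin's theorem \cite{mik} connects any closed connected manifold to a flat torus.

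Section~\ref{s:blow} states the main result (Theorem~\ref{t:main}) and its algebraic form (Corollary~\ref{c:alg}). It then blows up a given $n$-manifold $n-1$ times, after which the manifold is a hypersurface in an open flat manifold (Lemmas~\ref{l:lines} and~\ref{l:flat}).

Section~\ref{s:round} contains the main construction. At the cost of one blow-up, the corner between two orthogonal hypersurfaces with product collars can be rounded into another hypersurface with a product collar (Proposition~\ref{p:round}). The metric changes in only two variables, so the operation can be repeated. Section~\ref{s:tile} approximates our hypersurface by the boundary of a union of boxes and rounds its corners one at a time (Theorem~\ref{t:second}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Blowing Up Manifolds}
\label{s:blow}

\subsection{}
Manifolds, maps and metrics are $C^\infty$. Unless they are called closed, manifolds need not be compact or complete.

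Let $Z$ be a properly embedded submanifold of $N$ of codimension $r\ge2$, possibly disconnected or empty. The \emph{blow-up} $\beta:N_{\#Z}\to N$ replaces the \emph{center} $Z$ by its projectivized normal bundle, the \emph{exceptional divisor}. Near a point of $Z$, it is the product of a Euclidean space with
$$\{(x,\ell)\in\R^r\times\R\Pj^{r-1} \mid x\in\ell\}\longrightarrow\R^r.$$
The map $\beta$ is proper and surjective. An \emph{iterated blow-up} is a finite composition of such maps.

\begin{defn}
A Riemannian manifold is \emph{split} if every point has a neighborhood isometric to a product $S_1\times\dots\times S_k\times\Omega$, where the $S_i$ are surfaces of nonpositive curvature and $\Omega$ is open in a Euclidean space.
\end{defn}

\begin{defn}
A \emph{wall} of a split manifold $N$ is a properly embedded hypersurface $W$ such that each point of $W$ has a neighborhood in $N$ carrying a parallel unit vector field normal to $W$. A \emph{wall system} is a finite family of walls, any two of which are orthogonal wherever they meet. A \emph{tile} is the closure of a component of the complement of the walls.
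\end{defn}

\noindent Walls may be one-sided or disconnected. They are totally geodesic, and the walls of a system cross normally (Lemma~\ref{l:parallel}). Recall that the associahedra $K_3$ and $K_4$ are the interval and the pentagon. We call a tile \emph{associahedral} if it is compact, occupies a single orthant at each of its points, and is diffeomorphic as a manifold with corners to some product $K_3^{\,a}\times K_4^{\,b}$.

\begin{thm}
\label{t:main}
Every closed smooth manifold $M$ has an iterated blow-up $M_\#$ with a split metric and a wall system whose tiles are all associahedral. In particular, $M_\#$ has a smooth Riemannian metric of nonpositive sectional curvature.
\end{thm}

\noindent The proof is completed in Section~\ref{s:tile}. A split metric even has nonpositive curvature operator. Note that the centers are chosen in the course of the proof; we make no claim about a blow-up prescribed in advance.

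\begin{exmp}
The blow-up of $\R\Pj^2$ at four general points is $\overline{\mathcal M}_{0,5}(\R)$, which is tiled by twelve copies of $K_4$. Build each pentagon from five unit squares and smooth the cone point at its center. The ten boundary curves then form a wall system as in the theorem.
\end{exmp}

\begin{cor}
\label{c:alg}
Let $X$ be a smooth projective variety over $\R$. There is a composition $X'\to X$ of blow-ups along smooth centers defined over $\R$ such that $X'(\R)$ has a metric and a tiling as in Theorem~\ref{t:main}.
\end{cor}

\noindent This is proved at the end of the paper. The curvature bound cannot be made strict.

\begin{prop}
Let $M$ be a closed connected manifold of dimension at least three, and let $Z$ be a nonempty center. Then $M_{\#Z}$ has no metric of negative sectional curvature.
\end{prop}

\begin{proof}
Let $E$ be a component of the exceptional divisor, and let $c$ be a projective line in a fiber of $E\to Z$. The mod $2$ intersection number of $c$ and $E$ is one. Hence $c$ is nontrivial in $\pi_1(M_{\#Z})$, and $[E]$ is nonzero in mod $2$ homology. Since $c$ generates the fundamental group of the fiber, the image of $\pi_1(E)$ normalizes $\langle c\rangle$. In a closed negatively curved manifold this normalizer is infinite cyclic. By asphericity, the inclusion of $E$ would then factor up to homotopy through a circle. This gives $[E]=0$, because $\dim E\ge2$.
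\end{proof}

\subsection{}
Most of our blow-ups take place in an ambient manifold. The next lemma passes them down to a hypersurface.

\begin{lem}
\label{l:restrict}
Let $\beta:N_{\#Z}\to N$ be a blow-up, and let $F:N\to\R$ be a function such that $0$ is a regular value of $F\circ\beta$. Then $0$ is a regular value of $F$, the hypersurface $Y=F^{-1}(0)$ is transverse to $Z$, and $\beta^{-1}(Y)$ is the blow-up of $Y$ along $Y\cap Z$.
\end{lem}

\begin{proof}
The first claim follows from the chain rule. At a point $(z,\ell)$ of the exceptional divisor, the image of $d\beta$ is $T_zZ+\ell$. Suppose $dF$ vanishes on $T_zZ$ for some $z\in Y\cap Z$. As the codimension is at least two, $dF$ also vanishes on some normal line $\ell$. Then $(z,\ell)$ is a critical zero of $F\circ\beta$, a contradiction. So $F$ can be taken as one of the local coordinates along $Z$, and the last claim follows from the local model.
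\end{proof}

\subsection{}
We now simplify the tangent bundle. Splitting a bundle by blowing up the zeros of a section is a standard device. Here we must also account for the change in the tangent bundle itself.

\begin{lem}
\label{l:lines}
Every closed $n$-manifold, $n\ge1$, can be blown up $n-1$ times to give a manifold $M$ for which $TM\oplus\R$ is a direct sum of line bundles.
\end{lem}

\begin{proof}
We omit pullbacks from the notation. Suppose that on the current manifold $M$ we have
\begin{equation}
\label{e:ko}
[TM]=[L_1]+\dots+[L_{n-r}]+[V]\quad\text{in } KO(M),
\end{equation}
where the $L_i$ are line bundles and $V$ has rank $r\ge2$. At the start, $r=n$ and $V=TM$. Let $\sigma$ be any section of $V$ transverse to zero. The blow-up along its zero set is
$$M'=\{(x,\ell)\in\Pj(V)\mid\sigma(x)\in\ell\}.$$
Let $L\subset V$ be the tautological line bundle on $\Pj(V)$, and put $V'=V/L$. Then $M'$ is the zero set of the transverse section of $V'$ induced by $\sigma$, and $T\Pj(V)\cong TM\oplus(L\otimes V')$. Therefore
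$$[TM']=[TM]+[L\otimes V']-[V']=[L_1]+\dots+[L_{n-r}]+[L]+[L\otimes V'].$$
This is \eqref{e:ko} with $r-1$ in place of $r$. After $n-1$ steps the tangent bundle is stably isomorphic to a sum of $n$ line bundles. Over an $n$-dimensional complex, stably isomorphic real bundles of rank $n+1$ are isomorphic \cite[Chapter 9]{hus}, and the lemma follows.
\end{proof}

\begin{exmp}
No blow-up is needed for a stably parallelizable manifold, or for $\R\Pj^n$, where $T\R\Pj^n\oplus\R$ is a sum of $n+1$ tautological line bundles.
\end{exmp}

We use the following theorem of Gromov \cite{gro1} and Phillips \cite{phi}. Let $N$ be a manifold without closed components, and let $E$ be a foliated manifold whose foliation has normal bundle $\nu$. If there is a fiberwise surjective bundle map $TN\to\nu$, then there is a smooth map $N\to E$ transverse to every leaf.

\begin{lem}
\label{l:flat}
Let $M$ be a closed $n$-manifold such that $TM\oplus\R$ is a sum of line bundles. Then $M\times\R$ has an atlas whose transition maps are locally of the form
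$$(x_0,\dots,x_n)\longmapsto(\pm x_0,\dots,\pm x_n).$$
\end{lem}

\begin{proof}
Write $TM\oplus\R=L_0\oplus\dots\oplus L_n$, and reduce the structure group of each $L_i$ to $\{\pm1\}$. The total space $E$ then has local fiber coordinates $x_0,\dots,x_n$, each well defined up to sign. Their common level sets foliate $E$, with normal bundle the pullback of $TM\oplus\R$. Thus the map $M\times\R\to E$ sending $(p,t)$ to $0_p$ is covered by a fiberwise isomorphism onto the normal bundle. Take a map $M\times\R\to E$ transverse to the leaves, and pull back the $x_i$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rounding Corners}
\label{s:round}

\subsection{}
It is convenient to describe two-sided walls by equations.

\begin{defn}
A \emph{wall function} on a split manifold is a smooth function $u$ whose gradient is a parallel unit vector field on a neighborhood of $u^{-1}(0)$. We say that $u$ \emph{defines} the wall $u^{-1}(0)$.
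\end{defn}

\begin{lem}
\label{l:parallel}
Let $X_1,\dots,X_r$ be orthonormal parallel vector fields near a point of a split manifold. Then the point has a neighborhood isometric to $\Omega\times S$, where $S$ is split, $\Omega$ is open in $\R^r$, and the $X_j$ are the coordinate fields of $\Omega$.
\end{lem}

\begin{proof}
Take a product neighborhood with connected factors on which the fields are defined. The component of $X_j$ along each factor is parallel. A connected surface with a nonzero parallel field is flat, so $X_j$ is tangent to the product of the flat factors. Near the given point this product is Euclidean, and the $X_j$ are constant. Split off their span.
\end{proof}

\noindent In particular, the walls of a system through a given point are coordinate hyperplanes in such a factor $\Omega$. Each wall is itself split, and the other walls cut out a wall system on it.

\subsection{}
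We first round a corner in the plane, whose coordinates are $(s,t)$. Fix a smooth, even, convex function $\chi$ with $\chi(x)=|x|$ for $|x|\ge1$, and put
$$\mu(s,t)=\tfrac12\bigl(s+t+\chi(s-t)\bigr)-7.$$
This is the usual regularized maximum, shifted by a constant. Both of its partial derivatives are nonnegative, and
\begin{equation}
\label{e:mu}
\begin{gathered}
|\mu-\max(s,t)|\le7,\\
\partial_s\mu>0\ \Longrightarrow\ |\mu-s|\le7,\qquad
\partial_t\mu>0\ \Longrightarrow\ |\mu-t|\le7.
\end{gathered}
\end{equation}
Indeed, $0\le\mu+7-\max(s,t)\le\frac12$, and $\partial_s\mu>0$ forces $s>t-1$. The curve $\gamma=\mu^{-1}(0)$ consists of the rays $\{s=7,\,t\le6\}$ and $\{t=7,\,s\le6\}$, joined by an arc in $[6,7]^2$.

Let $\Pi$ be the blow-up of the plane at the point $(4,4)$. Let $\mathcal L$ be the following family of eight curves in $\Pi$: the curve $\gamma$, the exceptional circle, and the strict transforms of the lines $s=0,4,8$ and $t=0,4,8$. These curves cut the blown-up square $[0,8]^2$ into seven cells. Five are listed below, and the other two are the mirror images $B'$ and $C'$ of $B$ and $C$ in the diagonal. The last column assigns a new length to each side, in cyclic order, and names the cell across it.

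\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|l|l}
cell & image in the plane & sides\\ \hline
$A$ & $[0,4]^2$ & $7\,(D),\ 1\,(B),\ 4,\ 4,\ 1\,(B')$\\
$B$ & $[4,7]\times[0,4]$ & $5\,(B'),\ 1\,(A),\ 3,\ 4\,(C),\ 2\,(D)$\\
$C$ & $[7,8]\times[0,4]$ & $4\,(B),\ 1,\ 4,\ 1\,(H)$\\
$D$ & $[4,8]^2\cap\{\mu\le0\}$ & $7\,(A),\ 2\,(B),\ 7\,(H),\ 2\,(B')$\\
$H$ & $[4,8]^2\cap\{\mu\ge0\}$ & $7\,(D),\ 1\,(C),\ 4,\ 4,\ 1\,(C')$
\end{tabular}
\end{center}

\noindent The exceptional circle consists of the side between $A$ and $D$ and the side between $B$ and $B'$. The unlabeled sides lie on the boundary of the square, and they keep their Euclidean lengths. Note that $D$ was a triangle before the blow-up.

\begin{lem}
\label{l:model}
The surface $\Pi$ has a metric $h$ of nonpositive curvature for which $\mathcal L$ is a wall system and $\mu$ is a wall function, and which equals $ds^2+dt^2$ outside the preimage of a compact subset of $(0,8)^2$.
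\end{lem}

\begin{proof}
We begin with a model for each cell. The models of $C$, $C'$ and $D$ are Euclidean rectangles. For positive numbers $a_i$, $i\in\Z/5$, glue five rectangles of sizes $a_i\times a_{i+1}$ cyclically around a common vertex. This gives a right-angled pentagon with sides $a_{i-1}+a_{i+1}$ and one cone point of angle $5\pi/2$. The choices
$$(a_0,\dots,a_4)=\tfrac12(1,7,1,1,7)\qquad\text{and}\qquad\tfrac12(1,3,1,3,7)$$
give the sides $(7,1,4,4,1)$ of $A$ and $H$, and the sides $(5,1,3,4,2)$ of $B$ and $B'$.

Smooth the cone points in the standard way (compare \cite{gt}). Namely, for small $r_0>0$, replace $dr^2+(5r/4)^2d\vartheta^2$ by $dr^2+\lambda(r)^2d\vartheta^2$ on $r\ge-r_0$. Here $\lambda$ is smooth and convex, equal to $r+r_0$ near $-r_0$, and equal to $5r/4$ for $r\ge5r_0$. The curvature is $-\lambda''/\lambda\le0$, and nothing changes near the boundary of the pentagon.

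Next we define $h$ near the sides of the cells. At each vertex choose a chart whose axes are the two curves through it, using translates of $s$ and $t$ at the vertices off the exceptional circle. Each side is an embedded arc. Along it choose a chart $(x,y)$ in which it is $[0,\ell]\times\{0\}$, where $\ell$ is its assigned length, and which agrees with the charts at its two ends up to order, signs and translation. On the boundary of the square use Euclidean charts. Along $\gamma$ take $y=\mu$, which is allowed because $\mu$ equals $s-7$ or $t-7$ near the vertices of $\gamma$. The forms $dx^2+dy^2$ fit together to a flat metric on a thin neighborhood of all the sides.

A collar of the boundary of each cell is now isometric to a collar in its model. After the collar is shrunk, this isometry extends to a diffeomorphism of the two discs. Pull back the model metric to each cell, and use $ds^2+dt^2$ outside the square.
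\end{proof}

\subsection{}
We now insert this surface along the crossing of two walls.

\begin{nota}
For functions $u,v$ and a number $\ep>0$, put
$$u\vee_\ep v=\ep\,\mu(u/\ep,v/\ep),\qquad u\wedge_\ep v=-\bigl((-u)\vee_\ep(-v)\bigr).$$
\end{nota}

\begin{prop}
\label{p:round}
Let $N$ be a split manifold with a wall system $\W$, and let $u,v$ be wall functions defining two different members of $\W$. Let $U\subset N$ be open with compact closure. For all small $\ep>0$, the point $(4\ep,4\ep)$ is a regular value of $(u,v):U\to\R^2$. The blow-up $\beta:U_\#\to U$ along its preimage has a split metric and a wall system $\W_\#$ with the following properties.
\begin{enumerate}
\item The preimage of each $W\in\W$ is a member of $\W_\#$, and a wall function defining $W$ pulls back to a wall function.
\item The pullback of $u\vee_\ep v$ is a wall function defining a further member of $\W_\#$.
\item The preimage of an associahedral tile contained in $U$ is a union of associahedral tiles.
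\end{enumerate}
\end{prop}

\begin{proof}
The inner product of two parallel fields is locally constant. By compactness, for small $\ep$ the following statements hold at the points of $\overline U$, as do those with $u$ and $v$ exchanged.
\begin{enumerate}
\item[(a)] Near any point with $|u|\le9\ep$, the field $\nabla u$ is parallel and of unit length.
\item[(b)] Where $|u|\le9\ep$ and $|v|\le9\ep$, the fields $\nabla u$ and $\nabla v$ are orthogonal.
\item[(c)] Where $|u|\le9\ep$, the field $\nabla u$ is tangent to every member of $\W$ other than $u^{-1}(0)$.
\end{enumerate}
Put $\phi=(u/\ep,v/\ep):U\to\R^2$ and $O=\phi^{-1}\bigl((-1,9)^2\bigr)$. By Lemma~\ref{l:parallel}, the set $O$ is covered by metric products $\Omega\times S$ in which $S$ is split and $(u,v)$ is the projection to $\Omega\subset\R^2$. This proves the claim about the regular value. Over such a product, $U_\#$ is $\Omega_\#\times S$, where $\Omega_\#$ is $\Omega$ with the point $(4\ep,4\ep)$ blown up if it is present. Hence $\phi$ lifts to a map $\phi_\#:U_\#\to\Pi$.

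Let $g$ be the metric of $N$. Define
$$g_\#=\ep^2\phi_\#^*h+\beta^*(g-du^2-dv^2)\quad\text{over } O,$$
and $g_\#=g$ elsewhere. The displayed formula agrees with $g$ wherever $\phi$ lies outside a fixed compact subset of $(0,8)^2$, so $g_\#$ is smooth. On $\Omega_\#\times S$ it is the product of a nonpositively curved surface with $S$. Thus $g_\#$ is a split metric.

The system $\W_\#$ has members of two kinds. Those of the first kind are the preimages of the walls $W\in\W$ other than $u^{-1}(0)$ and $v^{-1}(0)$. By (c), inside $O$ such a wall has the local form $\Omega\times W'$ for a wall $W'$ of $S$, and near it a wall function depends only on the factor $S$. Its preimage $\Omega_\#\times W'$ is therefore a wall, wall functions pull back to wall functions, and these walls remain mutually orthogonal.

Those of the second kind are the preimages under $\phi_\#$ of the eight curves of $\mathcal L$. They include the preimages of $u^{-1}(0)$ and $v^{-1}(0)$, near which the metric is unchanged. Over $O$ they are locally products of a curve with $S$. By Lemma~\ref{l:model} they are walls there, orthogonal to each other and to the walls of the first kind. Outside $O$ they are pairwise disjoint, and each is locally a level set of $u$ or $v$ with value in $[0,8\ep]$. There (a) and (c) give the same conclusions. This proves (1). Statement (2) follows over $O$ from Lemma~\ref{l:model}. Outside $O$ it follows from (a), since $u\vee_\ep v$ equals $u-7\ep$ or $v-7\ep$ near its zeros.

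For (3), let $T\subset U$ be an associahedral tile. The function $u$ has constant sign in the interior of $T$. If the sign is negative, no positive level of $u$ meets $T$. If it is positive, then by (c) the flow of $\nabla u$ preserves the other walls and identifies
$$T\cap\{u\le9\ep\}\ \cong\ [0,9\ep]\times\bigl(T\cap\{u=0\}\bigr).$$
The last factor is a disjoint union of facets, possibly empty. The same holds for $v$, and the two flows commute. Hence the levels $u=8\ep$ and $v=8\ep$ cut $T$ into one piece diffeomorphic to $T$, pieces $[0,8\ep]\times T'$, and pieces $[0,8\ep]^2\times T''$. Here $T'$ and $T''$ are diffeomorphic to faces of $T$ of codimension one and two. The remaining walls miss the interior of the first piece. They cut $[0,8\ep]\times T'$ at the levels $4\ep$ and $7\ep$. They cut the blow-up of $[0,8\ep]^2\times T''$ into the products of $T''$ with the seven cells above, each of which is $K_3\times K_3$ or $K_4$. Every face of a product of intervals and pentagons is again such a product, so all these tiles are associahedral.
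\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tiling the Blow-up}
\label{s:tile}

\subsection{}
Theorem~\ref{t:main} is trivial in dimension zero. In positive dimension it follows from Lemma~\ref{l:lines} and the next result.

\begin{thm}
\label{t:second}
Let $M$ be a closed $n$-manifold such that $TM\oplus\R$ is a sum of line bundles. Then Theorem~\ref{t:main} holds for $M$. Moreover, each center can be taken to be the preimage of a regular value of a map to $\R^2$.
\end{thm}

\noindent The proof needs a union of boxes, a smooth equation for its boundary, and one lemma.

\subsection{}
Let $N=M\times\R$, let $f:N\to\R$ be the projection, and let $K=f^{-1}[-1,1]$. The atlas of Lemma~\ref{l:flat} gives $N$ a flat metric and globally defined continuous functions $y_i=|x_i|$. Distances in a chart will be measured in the maximum norm.

Choose $c>0$ such that $\max_i|\partial_if|>c$ on $K$. Then choose $\delta>0$ such that every point of $K$ is the center of an embedded coordinate cube of radius $3\delta$, on which $f$ varies by less than $1/10$ and each $\partial_if$ varies by less than $c$. The set
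$$Q=\{q\in N\mid -1\le f(q)\le0,\ \ y_i(q)\in\delta\Z\text{ for all }i\}$$
is finite. Choose distinct radii $r_q\in(\delta/2,\delta)$, for $q\in Q$, such that lower points get larger radii:
\begin{equation}
\label{e:order}
f(q')<f(q)\quad\Longrightarrow\quad r_{q'}>r_q.
\end{equation}
Finally, choose $\kappa>0$ such that
\begin{equation}
\label{e:kappa}
\delta/2+3\kappa<r_q<\delta-3\kappa,\qquad |r_q-r_{q'}|>2\kappa\ \text{ for } q\ne q'.
\end{equation}

Let $\theta:\R\to\R$ be smooth, odd and nondecreasing, with $\theta(x)=x$ for $|x|\le\kappa$ and $\theta(x)=2\kappa$ for $x\ge3\kappa$. For $q\in Q$ and $0\le i\le n$, put
$$u_{q,i}=\theta\bigl(|y_i-y_i(q)|-r_q\bigr).$$
By \eqref{e:kappa}, this function is locally constant near the sets $y_i=0$ and $y_i=y_i(q)$. So it is smooth on $N$, and it is a wall function. For fixed $i$ the zero sets are pairwise disjoint, since the numbers $\pm r_q$ are distinct modulo $\delta$. They also miss the wall $\{y_i\in\delta(\Z+\frac12)\}$. Let $\W$ consist of these $n+1$ walls and the zero sets of all the $u_{q,i}$. This is a wall system, and every tile meeting $K$ is a coordinate box with sides at most $\delta$.

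\subsection{}
Let $C_q$ be the open coordinate cube of radius $\delta$ about $q\in Q$, and let $d_q$ be the distance to $q$ in it. On $C_q$ we have $|y_i-y_i(q)|=|x_i-x_i(q)|$. Hence the function
$$\bar b_q=\begin{cases}\ \max_iu_{q,i}=\theta(d_q-r_q)&\text{on } C_q,\\ \ 2\kappa&\text{elsewhere}\end{cases}$$
is continuous, and it is negative exactly on the open box of radius $r_q$ about $q$. The union of these boxes is $\{\min_q\bar b_q<0\}$.

To smooth this equation, let $\rho_q:N\to[0,1]$ be a smooth function with compact support in $C_q$, equal to $1$ where $d_q\le r_q+3\kappa$. List $Q=\{q_1,\dots,q_k\}$ and put
\begin{equation}
\label{e:F}
\begin{gathered}
b'_q=u_{q,0}\vee\dots\vee u_{q,n},\qquad b_q=\rho_q\,b'_q+2\kappa(1-\rho_q),\\
F=b_{q_1}\wedge\dots\wedge b_{q_k}.
\end{gathered}
\end{equation}
The expressions are bracketed from the left. They involve a fixed number $m$ of operations $\vee$ and $\wedge$, and each operation has its own parameter $\ep_j$. We require
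\begin{equation}
\label{e:eta}
\eta:=7(\ep_1+\dots+\ep_m)<\kappa/2.
\end{equation}
Then \eqref{e:mu} gives
\begin{equation}
\label{e:close}
|b_q-\bar b_q|\le\eta,\qquad |F-\min\nolimits_q\bar b_q|\le\eta.
\end{equation}
In particular, a point with $|b_q|\le\eta$ lies in $C_q$ and has $d_q<r_q+\kappa$, so $b_q=b'_q$ near it. Define
$$Y=\{p\in N\mid F(p)=0,\ |f(p)|\le\tfrac12\}.$$

\begin{lem}
\label{l:stair}
The set $Y$ lies in $\{|f|<\frac12\}$. If $dF$ does not vanish on $Y$, then $Y$ is diffeomorphic to $M$.
\end{lem}

\begin{proof}
A point with $f=-\frac12$ is within $\delta/2$ of some $q\in Q$, so $\bar b_q=-2\kappa$ there. A point with $f=\frac12$ lies in no $C_q$. By \eqref{e:close}, $F$ is negative on the first level and positive on the second. This proves the first claim.

Let $\psi$ be a smooth odd function which vanishes on $[-c,c]$ and is positive on $(c,\infty)$. The vector field
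$$\xi=\sum_{i=0}^n\psi(\partial_if)\,\partial_i$$
is unchanged by sign changes of the coordinates, so it is globally defined. It satisfies $df(\xi)>0$ on $K$. We claim that $dF(\xi)\ge0$ at every point $p\in Y$.

By the chain rule, \eqref{e:mu}, and the remark after \eqref{e:close}, the covector $dF_p$ is a nonnegative combination of the $du_{q,i}$ for which
$$|b_q(p)|\le\eta\qquad\text{and}\qquad|u_{q,i}(p)|\le\eta.$$
Fix such a pair $(q,i)$, and work in the cube of radius $3\delta$ about $p$. We have $d_q(p)<r_q+\kappa$ and $|x_i(p)-x_i(q)|>r_q-\kappa$. Also $du_{q,i}=\sigma\,dx_i$ at $p$, where $\sigma=\pm1$ is the sign of $x_i(p)-x_i(q)$. Let $q'=q+\sigma\delta e_i$ be the next lattice point in this direction. Since $\delta-r_q<r_q$, the distance from $p$ to $q'$ is less than $r_q+\kappa$.

Suppose that $f(q')<f(q)$. Then $q'\in Q$, because $f(q')>f(p)-\frac1{10}>-1$. By \eqref{e:order} and \eqref{e:kappa},
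$$d_{q'}(p)<r_q+\kappa<r_{q'}-\kappa.$$
Thus $\bar b_{q'}(p)\le-\kappa$, and \eqref{e:close} gives $F(p)<0$, a contradiction. Therefore $f(q')\ge f(q)$, and $\sigma\,\partial_if\ge0$ somewhere on the segment from $q$ to $q'$. By the choice of $\delta$ we get $\sigma\,\partial_if(p)>-c$, and so
$$du_{q,i}(\xi)=\psi\bigl(\sigma\,\partial_if(p)\bigr)\ge0.$$
This proves the claim.

For small $\tau>0$, the field $\xi'=\xi+\tau\nabla F$ satisfies $df(\xi')>0$ on $K$ and $dF(\xi')>0$ on $Y$. Every trajectory of $\xi'$ in $\{|f|\le\frac12\}$ runs from the lower level to the upper one. Along it, $F$ passes from negative to positive values and has positive derivative at each zero. So the trajectory meets $Y$ exactly once, transversally. Following the flow gives a diffeomorphism $M\times\{-\frac12\}\to Y$.
\end{proof}

\subsection{}
It remains to choose the parameters so that $F$ becomes a wall function.

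\begin{proof}[Proof of Theorem~\ref{t:second}]
Start with the flat manifold $N_0=N$ and the system $\W$. Carry out the operations in \eqref{e:F} one at a time, first those defining the $b'_q$ and then those defining $F$. At the $j$th operation, apply Proposition~\ref{p:round} to the pullbacks of its two inputs, or to their negatives in the case of $\wedge$. For $U$ take the preimage of $\{|f|<1+1/j\}$ in $N_{j-1}$. It has compact closure because blow-ups are proper. Choose $\ep_j<\kappa/(14m)$ small enough for the proposition, so that \eqref{e:eta} holds. Call the resulting manifold $N_j$, and let $\pi_j:N_j\to N$ be the composite map.

By parts (1) and (2) of the proposition, the output of each operation is a wall function for a new member of the system, and the earlier wall functions remain available. Only the passage from $b'_q$ to $b_q$ needs comment. These functions agree near the zero set of $b_q$. So the pullback of $b_q$ is a wall function, and its zero set is a union of components of the wall defined by $b'_q$. We regard this union and the rest of that wall as two separate members of the system. In the end, $N_m$ is split, and $F\circ\pi_m$ is a wall function defining a member of its wall system.

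In particular, $0$ is a regular value of $F\circ\pi_m$. Put $Y_j=\pi_j^{-1}(Y)$ and $Y_0=Y$. Apply Lemma~\ref{l:restrict} over $\{|f|<\frac12\}$, for $j=m,m-1,\dots,1$. It shows that $dF\ne0$ on $Y$, that each $Y_{j-1}$ is transverse to the $j$th center, and that $Y_j$ is the blow-up of $Y_{j-1}$ along the intersection. By transversality, this intersection is the preimage of a regular value of a map $Y_{j-1}\to\R^2$. Lemma~\ref{l:stair} gives $Y\cong M$. Thus $M_\#=Y_m$ is an iterated blow-up of $M$ of the required kind.

The compact hypersurface $Y_m$ is a union of components of a wall of $N_m$. By Lemma~\ref{l:parallel} it is split, and the other walls cut out a wall system on it. The tiles of $\W$ meeting $Y$ are boxes contained in $K$. By part (3) of the proposition, every tile of $N_m$ meeting $Y_m$ is associahedral. The tiles of $Y_m$ are facets of these, so they are associahedral as well.
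\end{proof}

\begin{rem}
The blow-up in Lemma~\ref{l:model} serves only to remove the triangle $D$. If we leave the plane as it is and extend the metric arbitrarily over the cells, the same proof applies with no condition on the sign of the curvature. Thus any $M$ as in Theorem~\ref{t:second} itself has a metric which is locally a product of surfaces and a Euclidean space, and a tiling by products of intervals, triangles and pentagons. In dimension three, such tilings are dual to the cubulations of Cooper and Thurston \cite{ct}.
\end{rem}

\subsection{}
Every center we have used is the zero set of a transverse section of a vector bundle. This makes the passage to algebraic varieties short.

\begin{proof}[Proof of Corollary~\ref{c:alg}]
We first recall a standard approximation. Let $X\subset\Pj^d$ be smooth and projective over $\R$, let $\mathcal V$ be an algebraic vector bundle on $X$, and put $\omega=z_0^2+\dots+z_d^2$. Division by $\omega^k$ identifies $\mathcal V(2k)$ with $\mathcal V$ over $X(\R)$. For large $k$, the bundle $\mathcal V(2k)$ is generated by finitely many global sections. Any smooth section over $X(\R)$ is a combination of these with smooth coefficients. By the Weierstrass theorem, the coefficients can be $C^1$ approximated by functions $P/\omega^l$, with $P$ a form of degree $2l$. By Bertini's theorem, the sections of the globally generated bundle $\mathcal V(2k+2l)$ that are transverse to zero over $\mathbb C$ form a nonempty Zariski open set, whose real points are dense. So any smooth section can be $C^1$ approximated by a real algebraic section of an even twist of $\mathcal V$ which is transverse to zero. The zero scheme of this section is smooth, and blowing it up induces on $X(\R)$ the blow-up along its real points.

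In the proof of Lemma~\ref{l:lines}, the section $\sigma$ was an arbitrary transverse section of $V$. The initial bundle $V=TX$ is algebraic. If $V$ is algebraic and $\sigma$ is chosen as above, then $L$ and $V'$ are algebraic on the blow-up. Hence all these $n-1$ blow-ups can be made algebraically.

Now apply Theorem~\ref{t:second} to the resulting real locus, and let $Y_m\to\dots\to Y_0$ be the sequence it provides. Suppose $Y_{j-1}$ has been identified with the real locus of a smooth projective model. The next center is the zero set of a transverse section of the trivial bundle of rank two. A close algebraic approximation has an ambient isotopic zero set, so its blow-up has real locus diffeomorphic to $Y_j$. After $m$ steps we obtain $X'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
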